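\documentclass[10pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}
\newcommand{\R}{\boldsymbol{R}}
\newcommand{\C}{\boldsymbol{C}}
\newcommand{\Z}{\boldsymbol{Z}}
\newcommand{\op}{\operatorname}
\newcommand{\Ric}{\op{Ric}}
\newcommand{\Hess}{\op{Hess}}
\renewcommand{\Re}{\op{Re}}
\renewcommand{\Im}{\op{Im}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\title[Umbilics in Riemannian $3$-manifolds]
{The Loewner and Carath\'eodory conjectures\\ in Riemannian $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
In a generic Riemannian $3$-manifold, every isolated umbilic of every
smooth surface is shown to have index at most $5/2$, and this bound is
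optimal. Loewner's bound $1$ for real-analytic surfaces characterizes
conformal flatness. A closed $3$-manifold carries an open set of metrics
satisfying Carath\'eodory's conjecture exactly when it is orientable.
\end{abstract}
\maketitle

\section{Introduction}

Around an isolated umbilic of a surface, the principal directions make a
half-integral number of turns, called its {\it index}. For surfaces in
$\R^3$, {\it Loewner's conjecture} predicted that this number never
exceeds $1$, and {\it Carath\'eodory's conjecture} that a convex sphere
has two or more umbilics. Both hold for real-analytic surfaces, by the
theorem of Hamburger \cite{H} (see also Ivanov \cite{I}).
Ando-Fujiyama-Umehara \cite{AFU} found umbilics of arbitrarily high index
on surfaces of class $C^1$. Recently Alp\"oge, crediting J.-P.~Smith,
announced $C^\infty$-counterexamples to both conjectures, and
Ando-Umehara \cite{AU} gave a simpler construction with complete proofs.

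The two conjectures make sense in any Riemannian $3$-manifold $(N,g)$.
Guilfoyle \cite{G} showed that they can fail there: he fixed a plane or a
round sphere and adapted the metric to it, producing any prescribed index
in the first case and a single umbilic in the second. He also expressed
doubt that Carath\'eodory's conjecture holds in a generic $3$-manifold
(cf.\ \cite{GK}). These examples do not tell us which indices occur when
the metric is given in advance and the surface is free. That is the
question studied here.

Metrics and surfaces are of class $C^\infty$ unless stated otherwise, $N$
is connected, and the space of metrics carries the Whitney
$C^\infty$-topology. Our first result is that a Loewner inequality does
hold for all smooth surfaces once the metric is generic.

\begin{theorem}\label{thm:generic}
Let $N$ be a $3$-manifold.
\begin{enumerate}
\item For an open and dense set of metrics on $N$, every isolated umbilic
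of every surface has index between $-5/2$ and $5/2$.
\item For a non-empty open set of metrics on $N$, some surface has an
isolated umbilic of index $5/2$.
\end{enumerate}
\end{theorem}

The next theorem identifies the properties of $\R^3$ which are responsible
for Hamburger's theorem and for its failure in the smooth category.

\begin{theorem}\label{thm:analytic}
Let $(N,g)$ be a real-analytic Riemannian $3$-manifold.
\begin{enumerate}
\item All isolated umbilics of real-analytic surfaces in $N$ have index at
most $1$ if and only if $g$ is locally conformally flat.
\item Suppose that $N$ is closed. The indices of isolated umbilics of
smooth surfaces in $N$ are bounded above if and only if $N$ contains no
piece of a totally umbilic surface.
\end{enumerate}
\end{theorem}

For small spheres, Carath\'eodory's conjecture is decided by the
determinant of the Cotton-York tensor $C$ of $g$ (cf.\ \eqref{eq:C}).

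\begin{theorem}\label{thm:det}
Let $(N,g)$ be a Riemannian $3$-manifold.
\begin{enumerate}
\item If $\det C\ne0$ on a compact set $N_0$, there is a constant $H_0$
such that every sphere immersed in $N_0$ with mean curvature $|H|>H_0$ has
at least two umbilics.
\item If $\det C=0$ and $d(\det C)\ne0$ at $p$, then for every
sufficiently large number $H$ there is an embedded sphere with principal
curvatures $H+O(1/H)$ which has exactly one umbilic. These spheres shrink
to $p$ as $H\to\infty$, and they are real-analytic if $g$ is.
\end{enumerate}
\end{theorem}

On a closed manifold, an open and dense set of metrics satisfies either
the hypothesis of (1) with $N_0=N$ or that of (2) at some point (see
Section 6). We also obtain the following topological dichotomy.

\begin{theorem}\label{thm:orient}
Let $N$ be a closed $3$-manifold.
\begin{enumerate}
\item If $N$ is orientable, then for a non-empty open set of metrics every
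immersed sphere in $N$ has at least two umbilics.
\item If $N$ is not orientable, then for an open and dense set of metrics
$N$ contains an embedded strictly convex sphere with exactly one umbilic,
which is real-analytic if the metric is.
\end{enumerate}
\end{theorem}

The starting point is that the Codazzi equation ties the leading term of
an umbilic to the function $C(\nu,\nu)$, where $\nu$ is the unit normal
(Section 2). Theorems \ref{thm:generic} and \ref{thm:analytic} are proved
in Sections 3 and 4. In Section 5 we remove unwanted umbilics from a
sphere while controlling its curvature, and Section 6 contains the proofs
of Theorems \ref{thm:det} and \ref{thm:orient}. Hamburger's theorem is
used only for the ``if'' part of Theorem \ref{thm:analytic}\,(1).

\section{The order of an umbilic and the Cotton-York tensor}

Fix a local orientation of $N$, and let $P:=\Ric-(\op{scal}/4)g$. The
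{\it Cotton-York tensor} is defined by
\begin{equation}\label{eq:C}
C(X\times Y,Z):=(\nabla_XP)(Y,Z)-(\nabla_YP)(X,Z).
\end{equation}
Classically, $C$ is symmetric and trace-free, and it vanishes identically
if and only if $g$ is locally conformally flat. We also regard $C$ as an
endomorphism. Both $C$ and $\det C$ change sign with the orientation.

Let $S$ be a surface with unit normal $\nu$. We put $AX:=\nabla_X\nu$,
$H:=(\op{tr}A)/2$ and $A^\circ:=A-H\op{id}$. For a positive orthonormal
frame $(e_1,e_2,\nu)$ along $S$, we put
$$
Q:=\langle A^\circ e_1,e_1\rangle+i\langle A^\circ e_1,e_2\rangle,
\qquad c:=C(\nu,\nu).
$$
The umbilics are the zeros of $Q$, and the index is half of the winding
number of $Q$. The {\it order} of an umbilic $p$ is the order of vanishing
of $Q$ at $p$. An elementary argument (see Appendix A) gives
\begin{equation}\label{eq:order}
|\text{index}|\le m/2
\quad\text{for an isolated umbilic of finite order $m$}.
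\end{equation}
We take a coordinate $z=x+iy$ on $S$ centered at $p$, with
$\partial_x=e_1$ and $\partial_y=e_2$ at $p$. The homogeneous parts of
degree $k$ of the Taylor series of $Q$ and $c$ are denoted by $Q_k$ and
$c_k$. If $p$ has order $m$ and $Q_m$ has no zeros on $|z|=1$, then $p$ is
isolated, and its index is half of the winding number of $Q_m$.

\begin{proposition}\label{prop:jet}
Let $\nu\in T_pN$ be a unit vector and let $H\in\R$. Define a linear form
on $\nu^\perp$ by
$$
\ell(X):=(\nabla_XC)(\nu,\nu)+2H\,C(X,\nu).
$$
Consider the surfaces having an umbilic at $p$ with normal $\nu$ and mean
curvature $H$.
\begin{enumerate}
\item On one of them $p$ has order at least $4$ if and only if
$C(\nu,\nu)=0$ and $\ell=0$.
\item If $C(\nu,\nu)=0$ and $\ell\ne0$, then on one of them $p$ is an
isolated umbilic of index $3/2$. This surface is real-analytic if $g$ is.
\end{enumerate}
\end{proposition}

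The proof rests on two lemmas.

\begin{lemma}\label{lem:codazzi}
If $p$ is an umbilic of order at least $m\ge2$, then $c=O(|z|^{m-2})$ and
$$
c_{m-2}=4\Im\,(Q_m)_{zz}.
$$
\end{lemma}

\begin{proof}
Let $\theta(X):=\Ric(X,\nu)$ for $X$ tangent to $S$. The trace of the
Codazzi equation $(\nabla_XA)Y-(\nabla_YA)X=R(X,Y)\nu$ is
\begin{equation}\label{eq:div}
\op{div}A^\circ=dH+\theta.
\end{equation}
Taking the exterior derivative and using \eqref{eq:C}, we get
$$
d(\op{div}A^\circ)(e_1,e_2)=d\theta(e_1,e_2)
=c+\Ric(e_2,A^\circ e_1)-\Ric(e_1,A^\circ e_2).
$$
The last two terms are $O(|z|^m)$. If $Q_m=a+ib$, the left-hand side
equals $b_{xx}-b_{yy}-2a_{xy}=4\Im\,(Q_m)_{zz}$ up to $O(|z|^{m-1})$.
\end{proof}

\begin{lemma}\label{lem:modify}
Let $p\in S$ be an umbilic of order at least $m\ge1$. Let $q$ be a complex
homogeneous polynomial in $x,y$ of degree $m$ with
$\Im q_{zz}=\Im\,(Q_m)_{zz}$. Then there is a surface with the same
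$(m+1)$-jet at $p$ as $S$ on which $Q=q+O(|z|^{m+1})$. It can be taken
real-analytic if $g$ is.
\end{lemma}

\begin{proof}
Take coordinates $(x,y,t)$ of $N$ centered at $p$ whose coordinate vectors
at $p$ are $e_1,e_2,\nu$, and write $S$ as a graph $t=u(x,y)$. Adding to
$u$ a real homogeneous polynomial $v$ of degree $m+2$ changes the second
fundamental form by $-\Hess v+O(|z|^{m+1})$, and the first by
$O(|z|^{m+1})$. So $Q$ changes by $-2v_{\bar z\bar z}+O(|z|^{m+1})$.

Let $\mathcal P_k$ be the space of real homogeneous polynomials of degree
$k$, and consider
$$
0\longrightarrow\mathcal P_{m+2}
\xrightarrow{\ \partial_{\bar z}^2\ }\mathcal P_m\otimes\C
\xrightarrow{\ \Im\partial_z^2\ }\mathcal P_{m-2}\longrightarrow0 .
$$
The composition vanishes because $v_{zz\bar z\bar z}$ is real. The first
map is injective, since a real polynomial with $v_{\bar z\bar z}=0$ has
degree at most one in each of $z$ and $\bar z$. The second is clearly
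surjective. The real dimensions are $m+3$, $2m+2$ and $m-1$, so the
sequence is exact, and we can solve $Q_m-2v_{\bar z\bar z}=q$. Finally,
$u+v$ may be replaced by its Taylor polynomial of degree $m+2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:jet}]
On each surface under consideration, $c_0=C(\nu,\nu)$ and $c_1=\ell$.
Thus the ``only if'' part of (1) follows from Lemma \ref{lem:codazzi}.

Suppose that $c_0=0$, and start from any such surface. Lemma
\ref{lem:modify} with $m=1$ and $q=0$ makes the order at least $2$. By
Lemma \ref{lem:codazzi}, we can apply it again with $m=2$ and $q=0$, which
makes the order at least $3$. Now write $\ell=24\Im(\alpha z)$ with
$\alpha\in\C$. Since $4\Im(\alpha z^3)_{zz}=\ell$, a third application
gives $Q=\alpha z^3+O(|z|^4)$. This proves both assertions.
\end{proof}

We shall also use normal graphs $S_\phi:=\exp(\phi\nu)$. Let $T_\phi$ be
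the trace-free second fundamental form of $S_\phi$, pulled back to $S$.
It is affine in $\Hess\phi$, with coefficients depending smoothly on the
$1$-jet of $\phi$. Hence, on compact sets and for $C^1$-small $\phi$,
\begin{equation}\label{eq:graph}
T_\phi=A^\circ-(\Hess\phi)^\circ
+O\bigl((|\phi|+|d\phi|)(1+|\Hess\phi|)\bigr),
\end{equation}
where $\circ$ denotes the trace-free part on $S$. Wherever the error is
smaller in operator norm than $A^\circ-(\Hess\phi)^\circ$, the segment
joining this form to $T_\phi$ consists of indefinite forms. There $S_\phi$
has no umbilics, and the error does not affect indices.

In an isothermal coordinate $z$, we represent a trace-free symmetric form
$T$ by the function $T_{11}+iT_{12}$. Then $(\Hess\phi)^\circ$ is
represented by
\begin{equation}\label{eq:L}
\tfrac12L\phi+O(|d\phi|),\qquad
L\phi:=\phi_{xx}-\phi_{yy}+2i\phi_{xy}=4\phi_{\bar z\bar z}.
\end{equation}

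\section{The optimal bound for generic metrics}

Generic $3$-manifolds are known to contain no totally geodesic surfaces
(see \cite{EW}). We need a bound for the order of every umbilic. As in
\cite{G}, we vary the second fundamental form by changing the metric near
the surface.

\begin{proof}[Proof of Theorem \ref{thm:generic}\,{\rm(1)}]
By \eqref{eq:order}, it suffices to exclude umbilics of order at least
$6$. Let $J^6$ be the space of $6$-jets of metrics at $0\in\R^3$. After a
permutation of the coordinates $(x,y,t)$, a surface through $0$ is a graph
$f=(x,y,u(x,y))$ with $u(0)=0$. Let $I_{ij}$ be its first fundamental
form. Its second fundamental form is a positive multiple of
\begin{equation}\label{eq:h}
h_{ij}:=-(dt-du)(\nabla_{\partial_i}\partial_jf).
\end{equation}
The pair
$$
d_1:=h_{12}-I_{12}h_{22}/I_{22},\qquad d_2:=h_{11}-I_{11}h_{22}/I_{22}
$$
vanishes to the same order as $Q$. Its $5$-jet at $0$ has $42$
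components, and it depends rationally on the $6$-jet of $g$ and on the
$35$ coefficients of the $7$-jet of $u$. We thus have a map
$$
\Theta:J^6\times\R^{35}\longrightarrow\R^{42}.
$$

This map is a submersion. In fact, fix $u$ and replace $g$ by
$g+2(t-u)B$, where $B=B_{11}dx^2+2B_{12}dx\,dy$ has coefficients depending
on $(x,y)$. The metric at points of the surface is unchanged, and the
second fundamental form increases by $(dt-du)(\nu)B$. So $(d_1,d_2)$
increases by a fixed positive function times $(B_{12},B_{11})$, and the
$5$-jet of this increment is arbitrary.

Therefore $\Theta^{-1}(0)$ is a semi-algebraic set of codimension $42$.
Its projection to $J^6$ is semi-algebraic of codimension at least
$42-35=7$. Let $\mathcal Z\subset J^6$ be the closure of the set of jets
admitting an umbilic of order at least $6$. We have shown that
$\mathcal Z$ is semi-algebraic of codimension at least $7$. Being
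invariant under coordinate changes, it defines a closed stratified subset
of the bundle of $6$-jets of metrics on $N$. Since $7>3$, Thom's
transversality theorem shows that the metrics whose jets avoid this subset
form an open and dense set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}\,{\rm(2)}]
Let $B(z,\tau)$ be the trace-free symmetric form in $dx,dy$ represented by
$\tau z^5+i\tau^2z^2/2$. For $\epsilon>0$, consider the metric
$$
g_\epsilon:=dt^2+dx^2+dy^2+2\epsilon^2B(z,t/\epsilon)
$$
near the origin, and the graph $t=\epsilon U(z)$. For $i,j,k\in\{1,2\}$,
the Christoffel symbols along the graph satisfy
$\Gamma^t_{ij}=-\epsilon\,\partial_\tau B_{ij}$,
$\Gamma^k_{it}=O(\epsilon)$ and $\Gamma^k_{ij}=O(\epsilon^2)$, and the
others vanish. By \eqref{eq:h},
$$
h=\epsilon\bigl(B_\tau(z,U)-\Hess U\bigr)+O(\epsilon^3),\qquad
I=dx^2+dy^2+O(\epsilon^2).
$$
We compute $Q$ in the frame obtained by orthonormalizing
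$\partial_x,\partial_y$. Then $Q/\epsilon$ is a smooth function of
$\epsilon$, $z$ and the $2$-jet of $U$, which extends smoothly to
$\epsilon=0$ with the value
$$
z^5+iz^2U-2U_{\bar z\bar z}.
$$

We take as unknowns a point $w\in\C$ and a real polynomial $U$ of degree
at most $6$, and we require that the $4$-jet of $Q/\epsilon$ at $z=w$
vanish. This is a system of $30$ real equations in $2+28$ real unknowns.
For $\epsilon=0$ it has the solution $(w,U)=(0,0)$.

We claim that this solution is non-degenerate. A vector $(\zeta,v)$ in the
kernel of the linearized system satisfies
\begin{equation}\label{eq:kernel}
5\zeta z^4+iz^2v-2v_{\bar z\bar z}=O(|z|^5).
\end{equation}
The terms of degree $0$ and $1$ give
$v=a_0+2\Re(a_1z)+a_2|z|^2+O(|z|^4)$, where $a_0,a_2\in\R$ and
$a_1\in\C$. Applying $\Im\partial_z^2$ to \eqref{eq:kernel}, we get
$$
2a_0+8\Re(a_1z)+6a_2|z|^2+60\Im(\zeta z^2)=0.
$$
So $a_0=a_1=a_2=\zeta=0$. Then \eqref{eq:kernel} gives
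$v_{\bar z\bar z}=0$, and hence $v=0$, as claimed.

By the implicit function theorem, for a small $\epsilon>0$ there is a
non-degenerate solution at which the Taylor term of degree $5$ of
$Q/\epsilon$ is close to $(z-w)^5$. The point $w$ is then an isolated
umbilic of index $5/2$. Fix this $\epsilon$, and choose a metric on $N$
which agrees with $g_\epsilon$ in a chart around the umbilic. A
non-degenerate solution persists under small perturbations of the metric,
and the term of degree $5$ varies continuously. So all nearby metrics have
an umbilic of index $5/2$.
\end{proof}

\section{The indices in real-analytic manifolds}

\begin{proof}[Proof of Theorem \ref{thm:analytic}\,{\rm(1)}]
Suppose that $C\ne0$ at a point $p$. Being trace-free, it has a positive
and a negative eigenvalue. The plane spanned by the corresponding
eigenvectors contains a unit vector $\nu$ with $C(\nu,\nu)=0$, and $C\nu$
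is a non-zero vector in $\nu^\perp$. So $\ell\ne0$ for all but at most one
value of $H$, and Proposition \ref{prop:jet} gives a real-analytic surface
with an umbilic of index $3/2$.

Conversely, suppose that $w^4g$ is flat on an open set, where $w>0$. The
function $w$ is annihilated by the conformal Laplacian of $g$, so it is
real-analytic. Hence $N$ has real-analytic conformal charts into $\R^3$.
Umbilics and principal directions are conformally invariant, and an
isolated umbilic of a real-analytic surface in $\R^3$ has index at most
$1$ by \cite{H,I}.
\end{proof}

For the second assertion, we describe totally umbilic surfaces as integral
surfaces of a plane field. The integrability condition which appears below
was used for homogeneous metrics by Souam-Toubiana \cite{ST} and
Manzano-Souam \cite{MS}. We need the following result.

\begin{fact}[Nagano \cite{N}]\label{fact:nagano}
Let $\mathfrak g$ be a Lie algebra of real-analytic vector fields on a
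manifold. Through each point there passes an immersed submanifold whose
tangent space at each of its points is the space of values of
$\mathfrak g$ at that point.
\end{fact}

Let $UN$ be the unit tangent bundle, and let $\pi:UN\times\R\to N$ be the
projection. We write $\nu$ for the tautological unit section of $\pi^*TN$
and $H$ for the coordinate on $\R$. Then $c=C(\nu,\nu)$ is locally a
function on $UN\times\R$. Let $\mathcal D$ be the plane field consisting
of the vectors $V$ for which $X:=d\pi(V)$ satisfies
$$
X\perp\nu,\qquad\nabla_V\nu=HX,\qquad VH=-\Ric(X,\nu).
$$
Choose a real-analytic positive orthonormal frame $(X_1,X_2,\nu)$ locally
on $UN$, and let $V_j\in\mathcal D$ be the lift of $X_j$. The coefficients
of $V_j$ are real-analytic on $UN$ and polynomial in $H$. For a word
$J=(j_1,\dots,j_l)$, we put $V_J:=V_{j_1}\cdots V_{j_l}$ and $|J|:=l\ge0$.

\begin{lemma}\label{lem:words}
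\begin{enumerate}
\item At the point $(\nu,H)$ determined by an umbilic of order at least
$m\ge3$, we have $V_Jc=0$ for $|J|\le m-3$.
\item If all the functions $V_Jc$ vanish at some point, then $N$ contains
a piece of a totally umbilic surface.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\sigma:=(\nu,H):S\to UN\times\R$, and regard $X_j$ as a vector
field on $S$. By \eqref{eq:div}, the components of $d\sigma(X_j)-V_j$ are
$A^\circ X_j$ and $(\op{div}A^\circ)(X_j)$, which are $O(|z|^{m-1})$. So
if a function $f$ satisfies $f\circ\sigma=O(|z|^k)$ with $1\le k\le m$,
then $(V_jf)\circ\sigma=O(|z|^{k-1})$. By Lemma \ref{lem:codazzi}, we can
start from $f=c$ and $k=m-2$.

(2) The vector $Y:=d\pi[V_1,V_2]=\nabla_{V_1}X_2-\nabla_{V_2}X_1$ is
orthogonal to $\nu$. In dimension three,
$R(X_1,X_2)\nu=\Ric(X_2,\nu)X_1-\Ric(X_1,\nu)X_2$. Hence
\begin{align*}
\nabla_{[V_1,V_2]}\nu
&=\nabla_{V_1}(HX_2)-\nabla_{V_2}(HX_1)-R(X_1,X_2)\nu=HY,\\
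[V_1,V_2]H&=-V_1\bigl(\Ric(X_2,\nu)\bigr)+V_2\bigl(\Ric(X_1,\nu)\bigr)
=-c-\Ric(Y,\nu).
\end{align*}
That is, $[V_1,V_2]\equiv-c\,\partial_H$ modulo $\mathcal D$. By
induction, every iterated bracket of $V_1,V_2$ is the sum of a section of
$\mathcal D$ and of vector fields multiplied by functions $V_Jc$. So the
Lie algebra generated by $V_1,V_2$ has rank two at the given point. Fact
\ref{fact:nagano} yields an integral surface of $\mathcal D$. Its
projection to $N$ is an immersed surface with normal $\nu$ and
$A=H\op{id}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:analytic}\,{\rm(2)}]
Suppose that $N$ contains no totally umbilic piece. Fix a point of $UN$,
and let $\mathcal O$ be the ring of germs of real-analytic functions
there. Since $\mathcal O[H]$ is Noetherian, there is an integer $l$ such
that each $V_Jc$ with $|J|=l+1$ is an $\mathcal O[H]$-linear combination
of those with $|J|\le l$. These finitely many relations hold on
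$\Omega\times\R$, where $\Omega$ is a neighborhood of the point. Applying
$V_1$ and $V_2$ to them repeatedly, we express every $V_Jc$ in the same
way on $\Omega\times\R$.

By Lemma \ref{lem:words}\,(2), the functions $V_Jc$ with $|J|\le l$
therefore have no common zero on $\Omega\times\R$. By Lemma
\ref{lem:words}\,(1), an umbilic whose normal lies in $\Omega$ has order
at most $l+2$, whatever its mean curvature. Since $UN$ is compact, the
orders of all umbilics are bounded. So are the indices, by
\eqref{eq:order}.

Conversely, let $z$ be an isothermal coordinate on a totally umbilic
surface $S$. We transplant to $S$ the construction of Alp\"oge, in the
form given in \cite{AU}. The doubly periodic function
$$
F:=\sin^4x+3\sin^2x-\sin^4y-3\sin^2y+\sin x\sin y
$$
of \cite{AU} satisfies $LF=12-16(\sin^4x+\sin^4y)+2i\cos x\cos y$. So $LF$
takes its values in a compact subset of $\C\setminus[0,\infty)$. For an
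integer $k\ge2$, the function $\phi:=e^{-1/|z|}F(z^{-k})$ extends smoothly
to $z=0$ with vanishing Taylor series, and
\begin{gather*}
L\phi=e^{-1/|z|}\Bigl(k^2\bar z^{-2k-2}(LF)(z^{-k})+O(|z|^{-k-3})\Bigr),\\
|\phi|+|d\phi|=O\bigl(e^{-1/|z|}|z|^{-k-1}\bigr).
\end{gather*}
The first term of $L\phi$ dominates, and its winding number is $2k+2$. By
\eqref{eq:graph} and \eqref{eq:L}, the surface $S_\phi$ has an isolated
umbilic of index $k+1$.
\end{proof}

\section{The removal of umbilics}

\begin{proposition}\label{prop:remove}
There is an absolute constant $K$ with the following property. Let $S$ be
a sphere immersed in $(N,g)$ having an isolated umbilic $p$ of index $2$.
Then there are arbitrarily $C^1$-small functions $\phi$ on $S$, vanishing
near $p$, such that
$$
|\Hess\phi|\le K\max_S|A^\circ|
$$
and $p$ is the only umbilic of $S_\phi$.
\end{proposition}

We alter one real component of $A^\circ$ at a time, in the spirit of the
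removal of singularities of Gromov and Eliashberg (cf.\ \cite{Gr}). The
step is given by the next lemma. It was suggested by the fact that $LF$
omits a ray for the function $F$ of \cite{AU}.

\begin{lemma}\label{lem:step}
For $0<\kappa\le M$, there is a constant $\kappa'=\kappa'(\kappa,M)>0$
with the following property. Let $W:\Omega\to\C$ and
$a:\Omega\to[0,\infty)$ be smooth functions on an open set
$\Omega\subset\C$. Suppose that $a$ has compact support, $|W|\le M$ and
$|W+a|\ge\kappa$. Then there are arbitrarily $C^1$-small real functions
$\psi$, supported in $\op{supp}a$, whose second derivatives are bounded by
$3M$ and which satisfy $|W+L\psi|\ge\kappa'$.
\end{lemma}

\begin{proof}
Write $W=W_1+iW_2$. Let $\rho:\R\to[0,1]$ be a smooth function equal to
$0$ on $(-\infty,\kappa/8]$ and to $1$ on $[\kappa/4,\infty)$, and put
$\lambda:=\rho(a)\rho(W_1+a)$. At a point where $|W_2|\le\kappa/2$ we have
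$|W_1+a|\ge\kappa/2$, so one of the following holds:
\begin{equation}\label{eq:cases}
\text{(i) }\lambda=0\text{ and }W_1\le-\kappa/2,\qquad
\text{(ii) }W_1\ge\kappa/4,\qquad
\text{(iii) }\lambda=1.
\end{equation}

We put $\eta:=\kappa/20$ and make the following choices, in this order.
They depend only on $\kappa$ and $M$.
\begin{itemize}
\item A smooth $2\pi$-periodic function $G:\R\to[0,2M]$ which equals $2M$
on a short open interval $\Lambda$ and has mean value $\bar G\le\eta$.
\item A smooth $2\pi$-periodic function $b$ with $b'=1$ outside
$\Lambda+2\pi\Z$.
\item A number $\epsilon>0$ with $\epsilon(|b|+|b'|+|b''|)\le\eta$.
\item A number $\delta\in(0,\kappa/4)$ and a smooth function
$\chi:\R\to[0,2M]$, equal to $2M$ on $[-\delta,\delta]$ and supported in
$[-2\delta,2\delta]$, such that the mean value $\bar\chi(\tau)$ of
$s\mapsto\chi(\tau+\epsilon\cos s)$ is at most $\eta$ for every
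$\tau\in\R$.
\end{itemize}
The last choice is possible because the measure of
$\{s\in[0,2\pi]\,;\,|\tau+\epsilon\cos s|\le2\delta\}$ tends to zero with
$\delta$, uniformly in $\tau$.

Let $\alpha(\tau,s)$ and $\beta(s)$ be the functions which are
$2\pi$-periodic in $s$ with mean value zero and satisfy
$$
\alpha_{ss}=\chi(\tau+\epsilon\cos s)-\bar\chi(\tau),\qquad
\beta''=G-\bar G.
$$
For large $n$, we set
$$
\psi:=\frac{\lambda}{n^2}
\Bigl(\alpha(W_2,nx)-\beta(ny)+\frac\epsilon2\sin(nx)\,b(ny)\Bigr).
$$
Its $C^1$-norm is $O(1/n)$, and its second derivatives are at most
$2M+\eta+O(1/n)$ in absolute value. Moreover $W+L\psi=E_1+iE_2+O(1/n)$,
where
\begin{align*}
E_1&=W_1+\lambda\bigl(\chi(W_2+\epsilon\cos nx)+G(ny)+e\bigr),
\qquad|e|\le3\eta,\\
E_2&=W_2+\lambda\epsilon\cos(nx)\,b'(ny).
\end{align*}

Consider a point where $|E_2|\le\delta$. There
$|W_2|\le\delta+\eta<\kappa/2$, so \eqref{eq:cases} applies. In case (i),
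$E_1\le-\kappa/2$. In case (ii), $E_1\ge\kappa/4-3\eta=\kappa/10$. In case
(iii), either $G(ny)=2M$, or $b'(ny)=1$ and then
$\chi(W_2+\epsilon\cos nx)=\chi(E_2)=2M$. Either way
$E_1\ge M-3\eta\ge\kappa/2$. Thus $|E_1+iE_2|\ge\min(\delta,\kappa/10)$
everywhere, and we take $\kappa'$ to be half of this number.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:remove}]
Put $M_0:=\max|A^\circ|$, and let $D$ be a small closed disk centered at
$p$. The index at $p$ equals the Euler characteristic of $S$. So there is
a smooth trace-free symmetric form $T$ on $S$ which agrees with $A^\circ$
near $D$, vanishes only at $p$, and satisfies $|T|\le M_0$.

Using the vertices, edges and faces of a fine triangulation, we cover $S$
by three open sets, each of which is a finite disjoint union of isothermal
coordinate domains with conformal factor between $1/2$ and $2$. We split
$T-A^\circ$ by a partition of unity, and then into real and imaginary
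parts. Each resulting real function $f$ is written as $(f+f_0)-f_0$, where
$f_0\ge|f|$ is a cut-off function multiplied by $\max|f|$. A rotation of
the coordinate by $\pi/4$ multiplies representing functions by $\pm i$.
So we obtain
$$
T-A^\circ=T_1+\dots+T_{12},
$$
where each $T_j$ has compact support in one of the three open sets and
away from $D$, is bounded by an absolute multiple of $M_0$, and is
represented by a non-negative real function in suitable isothermal
coordinates.

We construct inductively functions $\phi_0=0,\phi_1,\dots,\phi_{12}$,
vanishing near $D$ and as $C^1$-small as we wish, such that
$$
R_j:=A^\circ-(\Hess\phi_j)^\circ+\sum_{i>j}T_i
$$
satisfies
$$
|R_j|\ge\kappa_j\ \text{ on }S\setminus D,\qquad
|\Hess\phi_j|\le K_jM_0 .
$$
Here $K_j$ is absolute, and $\kappa_j>0$ does not depend on the required
$C^1$-smallness. This holds for $R_0=T$. Given $\phi_{j-1}$, we apply
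Lemma \ref{lem:step} in the coordinate domains belonging to $T_j$, with
$D$ removed, to the functions $W$ and $a$ representing $R_{j-1}-T_j$ and
$T_j$. We can take $M$ to be an absolute multiple of $M_0$. Put
$\phi_j:=\phi_{j-1}-2\psi$. By \eqref{eq:L}, $R_j$ is represented in these
domains by $W+L\psi+O(|d\psi|)$, and it equals $R_{j-1}$ elsewhere. This
completes the induction.

For $\phi:=\phi_{12}$ we have
$|A^\circ-(\Hess\phi)^\circ|\ge\kappa_{12}$ on $S\setminus D$, while the
error in \eqref{eq:graph} tends to zero with the $C^1$-norm of $\phi$. So
$S_\phi$ has no umbilics outside $D$, and on $D$ it coincides with $S$.
\end{proof}

\section{Proofs of the theorems on spheres}

By the Poincar\'e-Hopf formula, a sphere with fewer than two umbilics has
exactly one, of index $2$. By \eqref{eq:order} its order is at least $4$.
So Proposition \ref{prop:jet} shows that, at this umbilic,
\begin{equation}\label{eq:four}
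C(\nu,\nu)=0,\qquad
(\nabla_XC)(\nu,\nu)+2H\,C(X,\nu)=0\quad(X\perp\nu).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:det}]
The equations \eqref{eq:four} imply $2|H|\,|C\nu|\le|\nabla C|$. Hence (1)
holds with $H_0:=\frac12\max_{N_0}|\nabla C|\,|C^{-1}|$.

We prove (2), beginning with the solution of \eqref{eq:four}. Since
$d(\det C)\ne0$, the eigenvalues of $C$ at $p$ are $\mu,-\mu,0$ with
$\mu>0$. Let $\nu_0$ be a unit vector in the kernel. For $\nu\in UN$,
define $\Gamma(\nu)\in\nu^\perp$ by
$\langle\Gamma(\nu),X\rangle=(\nabla_XC)(\nu,\nu)$ for $X\perp\nu$. With
$s=1/H$, the system \eqref{eq:four} reads
$$
C\nu+\frac s2\,\Gamma(\nu)=0.
$$
For $s=0$ it is solved by $\nu_0$, and the derivative of $\nu\mapsto C\nu$
on $UN$ is surjective there. Indeed, the directions tangent to the fiber
are mapped onto $\nu_0^\perp$, and the horizontal lift of $X$ is mapped to
a vector with $\nu_0$-component
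$$
(\nabla_XC)(\nu_0,\nu_0)=-\mu^{-2}\,d(\det C)(X).
$$
So for all large $H$ there is a solution $\nu_H\in T_{p_H}N$, with
$\nu_H\to\nu_0$. Proposition \ref{prop:jet} provides a surface on which
$p_H$ is an umbilic of order at least $4$.

We next arrange that the index is $2$. Let $\gamma$ be a geodesic of this
surface starting at $p_H$ with unit velocity $X$. At $p_H$ we have
$\nabla A^\circ=0$, and $dH=-\theta$ by \eqref{eq:div}. So the covariant
derivatives in $N$ along $\gamma$ are, at $p_H$,
$$
\gamma''=-H\nu,\qquad\nu'=HX,\qquad\nu''=-\Ric(X,\nu)X-H^2\nu.
$$
Since $C(\nu,\nu)=0$ at $p_H$, differentiating $c=C(\nu,\nu)$ twice gives
$$
c_2(X)=H^2C(X,X)+O(H).
$$
The restriction of $C$ to $\nu_H^\perp$ converges to the non-zero
trace-free form $C|_{\nu_0^\perp}$. Hence, if we write
$$
c_2=48\Im(\alpha z^2)+24\beta|z|^2\qquad(\alpha\in\C,\ \beta\in\R),
$$
then $|\beta|<|\alpha|$ for large $H$. The polynomial
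$q:=\alpha z^4+i\beta z^3\bar z$ satisfies $4\Im q_{zz}=c_2$. By Lemmas
\ref{lem:codazzi} and \ref{lem:modify}, there is a surface germ $S'$ with
the same $2$-jet at $p_H$ on which $Q=q+O(|z|^5)$. The polynomial $q$ has
no zeros on $|z|=1$ and its winding number is $4$. So $p_H$ is an isolated
umbilic of $S'$ of index $2$.

Now take normal coordinates of $N$ centered at $p_H$. Let $\Sigma$ be the
Euclidean sphere of radius $1/H$ through the origin with outward normal
$\nu_H$ there. Along $\Sigma$, the metric is Euclidean up to $O(H^{-2})$
and its Christoffel symbols are $O(1/H)$. So the shape operator of
$\Sigma$ is $H\op{id}+O(1/H)$. At the origin it is exactly $H\op{id}$, so
$\Sigma$ and $S'$ have the same $2$-jet there.

Write $S'$ as a graph over $\Sigma$, and cut off the graph function at a
small radius $r$. Since this function is $O(|z|^3)$, the result has
$C^2$-norm $O(r)$ for fixed $H$. For small $r$ we get an embedded sphere
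which agrees with $S'$ near $p_H$ and still has $A=H\op{id}+O(1/H)$.
Proposition \ref{prop:remove} turns it into an embedded sphere whose only
umbilic is $p_H$. Since $|\Hess\phi|=O(1/H)$ and $\phi$ is arbitrarily
$C^1$-small, the principal curvatures remain $H+O(1/H)$.

Finally, let $g$ be real-analytic. Then so are the normal coordinates, and
our sphere is a radial graph over $\Sigma$. We approximate the radial
function in $C^7$ by a polynomial. After a small polynomial correction,
the two functions have the same $6$-jet at $p_H$. The change in $Q$ near
$p_H$ is then bounded by an arbitrarily small multiple of $|z|^5$, whereas
$|Q|$ is at least a positive multiple of $|z|^4$. Away from $p_H$, the
tensor $A^\circ$ is bounded away from zero. So the approximating
real-analytic sphere also has $p_H$ as its only umbilic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:orient}\,{\rm(2)}]
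We first show that, on any closed $N$, the metrics for which
$d(\det C)\ne0$ at every zero of $\det C$ form an open and dense set.
Openness is clear. The tensor $C$ at a point is an affine function of the
third derivatives of the metric, once the $2$-jet is fixed. Its linear
part is $SO(3)$-equivariant. It is also non-zero: for the plane $t=0$ in
the metric $dt^2+dx^2+dy^2+2tB$, where $B$ is represented by $iz^2$, Lemma
\ref{lem:codazzi} gives $c(0)=8$. The trace-free symmetric forms are an
irreducible representation, so $C$ is a submersion from the space of
$3$-jets.

Among trace-free symmetric forms, $\{\det=0\}$ consists of the origin,
which has codimension $5$, and of a hypersurface on which $\det$ has
non-zero differential. Thom's transversality theorem now gives density.

If $N$ is not orientable, $\det C$ changes sign when continued along an
orientation-reversing loop. So it has a zero, and Theorem
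\ref{thm:det}\,(2) applies to every metric in the above set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:orient}\,{\rm(1)}]
Consider the following condition on the tensors $C$ and $\nabla C$ at a
point:
\begin{itemize}
\item[$(*)$] for every unit vector $\nu$ with $C(\nu,\nu)=0$, the linear
forms $X\mapsto(\nabla_XC)(\nu,\nu)$ and $X\mapsto C(X,\nu)$ on
$\nu^\perp$ are linearly independent.
\end{itemize}
This is an open condition, because the unit sphere is compact, and it
excludes \eqref{eq:four} for all $H$. Since $N$ is closed, it suffices to
find one metric satisfying $(*)$ everywhere.

We first check $(*)$ on the Heisenberg group. It has an orthonormal frame
with $[E_1,E_2]=E_3=:\xi$ and $[\xi,E_1]=[\xi,E_2]=0$, for which
$$
\nabla_X\xi=\tfrac12X\times\xi,\qquad
\Ric=\xi\otimes\xi-\tfrac12g,\qquad
C=\tfrac12(g-3\,\xi\otimes\xi).
$$
If $C(\nu,\nu)=0$, then $\langle\xi,\nu\rangle^2=1/3$, and for $X\perp\nu$
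we have
$$
(\nabla_XC)(\nu,\nu)
=-\tfrac32\langle\xi,\nu\rangle\langle X,\xi\times\nu\rangle,\qquad
C(X,\nu)=-\tfrac32\langle\xi,\nu\rangle\langle X,\xi\rangle .
$$
The vector $\xi\times\nu$ and the projection of $\xi$ to $\nu^\perp$ are
non-zero and mutually orthogonal. So $(*)$ holds.

By Martinet's theorem \cite{M}, every closed orientable $3$-manifold has a
contact form $\omega$. Let $Y$ be its Reeb field. Choose a metric on
$\ker\omega$ with area form $d\omega$, and let $e_1,e_2$ be a local
orthonormal frame of $\ker\omega$ with $d\omega(e_1,e_2)=1$. For $t>0$,
let $g_t$ be the metric on $N$ in which
$$
E_1:=e_1/t,\qquad E_2:=e_2/t,\qquad E_3:=-Y/t^2
$$
are orthonormal. The fields $[e_1,e_2]+Y$ and $[Y,e_j]$ lie in
$\ker\omega$. Hence, as $t\to\infty$, the structure functions of this
frame converge to the constants of the Heisenberg group, and their
iterated derivatives along the frame converge to zero. With finitely many
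local frames, the convergence is uniform on $N$. The components of $C$ and
$\nabla C$ are universal polynomials in these quantities. So $g_t$
satisfies $(*)$ everywhere for large $t$.
\end{proof}

\appendix
\section{The index at a zero of finite order}

We include a proof of \eqref{eq:order}, since the leading term of $Q$ is
allowed to vanish along lines.

\begin{lemma}
Let $Q$ be a smooth complex-valued function with an isolated zero of
finite order $m$ at $0\in\R^2$. Then its winding number around $0$ is at
most $m$ in absolute value.
\end{lemma}

\begin{proof}
After a rotation of the coordinates and multiplication of $Q$ by a
constant, we have $Q(0,y)=y^m+O(|y|^{m+1})$. Choose $\epsilon>0$ and then
$\delta>0$ so small that the rectangle $|x|\le\delta$, $|y|\le\epsilon$
has the following properties. The function $Q$ has no other zero in it,
$\partial_y^m\Re Q>0$ on it, and $|\Im Q|<|\Re Q|$ on its horizontal
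sides.

Follow a continuous branch of $\arg Q$ around the boundary. Along each
horizontal side, the multiple of $\pi$ nearest to $\arg Q$ is constant.
On each vertical side, $\Re Q$ has at most $m$ zeros by Rolle's theorem.
So $\arg Q$ passes through at most $m$ odd multiples of $\pi/2$ there, and
the nearest multiple of $\pi$ changes by at most $m\pi$. The total change
of $\arg Q$ is therefore at most $2m\pi$ in absolute value.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AFU} N.~Ando, T.~Fujiyama and M.~Umehara,
{\it $C^1$-umbilics with arbitrarily high indices},
Pacific J. Math. {\bf 288} (2017), no.~1; arXiv:1508.03685.

\bibitem{AU} N.~Ando and M.~Umehara,
{\it A simple construction of smooth counterexamples to the Loewner and
Carath\'eodory conjectures}, arXiv:2610.34036.

\bibitem{EW} H.~M.~El-Hasan and F.~Wilhelm,
{\it Random $3$-manifolds have no totally geodesic submanifolds},
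arXiv:2404.01581.

\bibitem{Gr} M.~Gromov, {\it Partial Differential Relations},
Springer, 1986.

\bibitem{G} B.~Guilfoyle, {\it On isolated umbilic points},
Comm. Anal. Geom. {\bf 28} (2020), 2005--2018.

\bibitem{GK} B.~Guilfoyle and W.~Klingenberg,
{\it The three obdurate conjectures of differential geometry},
arXiv:2502.11716.

\bibitem{H} H.~Hamburger,
{\it Beweis einer Carath\'eodoryschen Vermutung I, II, III},
Ann. of Math. {\bf 41} (1940), 63--86;
Acta Math. {\bf 73} (1941), 175--228 and 229--332.

\bibitem{I} V.~V.~Ivanov, {\it The analytic Carath\'eodory conjecture},
Sibirsk. Mat. Zh. {\bf 43} (2002), 314--405.

\bibitem{MS} J.~M.~Manzano and R.~Souam,
{\it The classification of totally umbilical surfaces in homogeneous
$3$-manifolds}, arXiv:1302.2876.

\bibitem{M} J.~Martinet,
{\it Formes de contact sur les vari\'et\'es de dimension $3$},
Lecture Notes in Math. {\bf 209}, Springer, 1971, 142--163.

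\bibitem{N} T.~Nagano,
{\it Linear differential systems with singularities and an application to
transitive Lie algebras}, J. Math. Soc. Japan {\bf 18} (1966), 398--404.

\bibitem{ST} R.~Souam and E.~Toubiana,
{\it Totally umbilic surfaces in homogeneous $3$-manifolds},
arXiv:math/0604391.
\end{thebibliography}
\end{document}
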